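\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[width=16cm,height=22cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definitionN}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\Cl}{\mathrm{Cl}}
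\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\eps}{\varepsilon}

\title{The anyons of Kitaev's honeycomb model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the superselection theory of the chiral phases of Kitaev's honeycomb model on the infinite plane.
For every vortex-free state with Chern number $\nu\neq0$, we prove Haag duality for cones and show that the cone algebras agree, up to an arbitrarily small angular error, with the even part of $|\nu|$ chiral free fermions on the circle.
As the main result, we deduce that the braided category of superselection sectors is the one predicted by Kitaev's sixteenfold way.
For $\nu=\pm1$, it is an Ising category.
\end{abstract}

\tableofcontents

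\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

In 2006, Kitaev \cite{Kitaev} solved a model of spins on the honeycomb lattice by rewriting it in terms of free Majorana fermions in a static $\Z_2$ gauge field.
He argued that when the fermions are gapped, the excitations are anyons whose fusion and braiding depend only on the Chern number $\nu$ of the fermions, taken modulo $16$.
This prediction is called the \emph{sixteenfold way}.
Its best known case is $\nu=\pm1$, where the anyons are those of the non-abelian Ising theory.

Kitaev's derivation takes for granted that the excitations form a braided fusion category, and that there are none besides those he exhibits.
A definition of anyons that presupposes neither was given later by Naaijkens \cite{Naaijkens} and extended by Ogata \cite{Ogata}.
It attaches a braided category of \emph{superselection sectors} to any pure state of a planar spin system that satisfies a form of Haag duality.
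This turns the sixteenfold way into a mathematical question: Do Kitaev's states satisfy Haag duality, and is their category of sectors the predicted one?
We answer both parts affirmatively for all $\nu\neq0$.

Sectors have been classified for quantum double models \cite{FN,BV}, for Levin--Wen models \cite{BK} (see \cite{NPW} concerning Haag duality), and recently for quantum dimer models \cite{Xu}.
All these anyon theories are Drinfeld centers, so none is chiral, and the computations start from explicit string operators.
Chiral categories are realized in \cite{FLPS}, but by nets whose local algebras are not tensor products of matrix algebras.
In \cite{Sopenko} and \cite{JST}, lattice objects are built out of a given conformal field theory.
To our knowledge, neither Haag duality nor the list of sectors has been established in the literature for any of Kitaev's states with $\nu\neq0$.

Our method shares its Fock space setting with, and resembles, Ludewig's construction of the fusion product on the spinor bundle of loop space \cite{Ludewig}, which builds on ideas of Stolz and Teichner.
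There, the Fock space over a loop is viewed as an invertible bimodule for the Clifford von Neumann algebras of two complementary paths.
Its Connes fusion is never computed directly.
Instead, a frame along the loop provides an orthogonal transformation which respects both the polarization and the decomposition into paths, and which carries the question to one standard Fock space over the circle.
Our argument is analogous, with cones in place of paths.
One difference is that the lattice contains neither a circle nor a frame, so that the transformation has to be constructed.

\medskip
The argument has three parts, which we now outline.

\paragraph{The cone algebras.}
The fermions of the model are described by a Lagrangian $L\subset\ell^2(\V)$, where $\V$ is the vertex set of the lattice.
We assume only that the projection onto $L$ has rapidly decaying matrix entries, and call such Lagrangians \emph{local}.
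Translation invariance is not required.
Kitaev's construction turns $L$ into a \emph{vortex-free state} $\omega_L$ of the spin algebra $\A=\bigotimes_\V M_2(\C)$.
For $\Lambda\subset\V$, let $\RR(\Lambda)$ be the von Neumann algebra generated by the spins in $\Lambda$ in the GNS representation.
In \S\ref{SecCones}, we fix the gauge along a spanning forest with one tree in each of finitely many cones.
This identifies the GNS space with the even part of a Fock space, and the cone algebras with even parts of Clifford von Neumann algebras.

\paragraph{The circle at infinity.}
For an interval $I\subset S^1$, let $\Lambda_I$ be the set of vertices with polar angle in $I$, and let $I^\eps$ be the $\eps$-neighborhood of $I$.
Let $\E_n$ be the conformal net formed by the even part of $n$ chiral Majorana fermions.

\begin{theoremA}
Let $L$ be a local Lagrangian.
Then $\omega_L$ is pure, and $\RR(\Lambda)'=\RR(\Lambda^c)$ for every cone $\Lambda$.
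If $L$ has Chern number $n>0$, then for every $\eps>0$ there is a unitary $\Theta$ from the GNS space onto the vacuum space of $\E_n$ such that
\[
\Theta\,\RR(\Lambda_I)\,\Theta^*\subset\E_n(I^\eps)
\qquad\text{and}\qquad
\E_n(I)\subset\Theta\,\RR(\Lambda_{I^\eps})\,\Theta^*
\]
whenever $I^\eps$ is not dense.
For Chern number $-n$, the same holds after reflecting $S^1$.
\end{theoremA}

This is a bulk-edge correspondence for algebras of observables, in which no edge is ever cut.
The substitute for the frame comes from the Toeplitz operator of the polar angle on $L$.
Its index is the Chern number, and we show that it is a Hilbert--Schmidt perturbation of a shift.
The unitary which exhibits this turns out to preserve angles, again up to Hilbert--Schmidt errors.
These are exactly the errors that Fock representations tolerate.

\paragraph{The sixteenfold way.}
Anyons are defined as follows \cite{Naaijkens,Ogata}.

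\begin{definitionN}
A \emph{superselection sector} of $\omega_L$ is a representation of $\A$ that is unitarily equivalent to the GNS representation on the complement of each cone.
\end{definitionN}

The tensor product of sectors is their Connes fusion over a cone algebra \cite{FLPS}.
Theorem~A lets us carry it to the circle, where it is known.
This gives our main result.

\begin{theoremB}
Let $L$ be a local Lagrangian with Chern number $\nu\neq0$.
The superselection sectors of $\omega_L$ form a braided $W^*$-tensor category equivalent to $\Rep(\E_{|\nu|})$, with the braiding reversed if $\nu<0$.
In particular, every sector is a direct sum of irreducible ones, and the finite sums form a modular category with the following simple objects.
\begin{enumerate}
\item[(i)] For odd $\nu$, they are $1,\psi,\sigma$, with $\psi\otimes\psi=1$, $\psi\otimes\sigma=\sigma$ and $\sigma\otimes\sigma=1\oplus\psi$.
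\item[(ii)] For even $\nu$, they are $1,\psi,\sigma_+,\sigma_-$. They form the group $\Z_2\times\Z_2$ if $4$ divides $\nu$, and the group $\Z_4$ otherwise.
\end{enumerate}
The twist of $\psi$ is $-1$, and the twist of $\sigma$, respectively $\sigma_\pm$, is $e^{2\pi i\nu/16}$.
\end{theoremB}

\paragraph{Further discussion.}
Both theorems concern the vortex-free state, which is the object of Kitaev's analysis, and no Hamiltonian enters their proofs.
In Appendix~\ref{AppGap}, we check that Kitaev's states are gapped ground states of finite range interactions once a plaquette term penalizes vortices.
We do not study whether that term can be omitted.
By \cite{Ogata}, the tensor category of sectors is unchanged by quasi-local automorphisms, so it is not a special feature of the solvable point.

We leave out $\nu=0$, where there is no chiral net to compare with.
All sixteen categories already occur for $\nu\neq0$.
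Finally, the unitary $\Theta$ depends on $\eps$, and we do not claim that Theorem~A holds with $\eps=0$.

\setcounter{section}{-1}
\section{Preliminaries on free fermions}

This section collects what we need about Fock spaces and about the net $\E_n$.
All Hilbert spaces are separable.
We write $X\equiv Y$ if $X-Y$ is a Hilbert--Schmidt operator, and $\|\cdot\|_p$ for the Schatten norms.

\subsection{Fock representations}

As in \cite{Ludewig}, a \emph{``real'' Hilbert space} is a complex Hilbert space $H$ with a conjugation $v\mapsto\bar v$.
Subspaces and operators are called ``real'' if they are compatible with the conjugation, and ``real'' unitaries are called \emph{orthogonal}.
The Clifford $C^*$-algebra $\Cl(H)$ is generated by elements $c(v)$, linear in $v\in H$, with
\[
c(v)^*=c(\bar v),\qquad c(v)c(w)+c(w)c(v)=2\langle\bar v,w\rangle .
\]
If $H$ is infinite-dimensional, the even part $\Cl(H)^\ev$ is a UHF algebra, hence simple.

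A \emph{Lagrangian} is a subspace $L\subset H$ with $\bar L=L^\perp$, and $P_L$ is the projection onto it.
The algebra $\Cl(H)$ acts irreducibly on the Fock space $\F_L=\F_L^+\oplus\F_L^-$, the completed exterior algebra of $L$, with $c(v)\xi=\sqrt2\,v\wedge\xi$ for $v\in L$.
The vacuum vector is denoted by $\Omega$.
We use two classical results.

\begin{enumerate}
\item[(F1)] \emph{The Segal--Shale criterion} \cite[Ch.~3]{PR}.
If $U\colon H\to H'$ is orthogonal and $UP_LU^*\equiv P_{L'}$, then there is a unitary $\Theta\colon\F_L\to\F_{L'}$ with $\Theta c(v)\Theta^*=c(Uv)$. It is either even or odd.
\item[(F2)] \emph{Twisted duality} \cite{BJL}.
If $K\subset H$ is a closed ``real'' subspace, then the even operators on $\F_L$ that commute with $\Cl(K)$ are precisely the even elements of $\Cl(K^\perp)''$.
\end{enumerate}

Let $\RR_L(K)$ be the von Neumann algebra generated by $\Cl(K)^\ev$ on $\F_L^+$.
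The next lemma says that $\F_L^+$ is an invertible $\RR_L(K)$-$\RR_L(K^\perp)^{\mathrm{op}}$-bimodule.

\begin{lemma}\label{LemEvenDuality}
If $K\neq0$, then $\RR_L(K)'=\RR_L(K^\perp)$. In particular, $\RR_L(H)=\mathrm B(\F_L^+)$.
\end{lemma}

\begin{proof}
The two algebras commute.
Let $x\in\RR_L(K)'$, and put $\gamma=c(v)$ for a unit vector $v=\bar v\in K$.
The even operator $x\oplus\gamma x\gamma$ on $\F_L^+\oplus\F_L^-$ commutes with $\gamma$ and with $\Cl(K)^\ev$, hence with $\Cl(K)$.
By (F2), it lies in the weak closure of $\Cl(K^\perp)^\ev$.
Now restrict to $\F_L^+$.
\end{proof}

\subsection{The even fermion net}

An \emph{interval} is a non-empty, non-dense, connected open subset $I$ of $S^1=\mathbb R/2\pi\Z$, and $|I|$ is its length.
Fix $n\geq1$.
Let $H_0$ be the space of antiperiodic $L^2$-functions on $S^1$ with values in $\C^n$, with pointwise conjugation, and let $H_0(I)$ consist of the functions supported in $I$.
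Let $L_0$ be the closed span of the functions $e^{-irt}\xi$, where $r\in\{\frac12,\frac32,\dots\}$ and $\xi\in\C^n$.
We put
\[
\E_n(I)=\RR_{L_0}(H_0(I)).
\]
A \emph{representation} of $\E_n$ is a family of normal representations $\rho_I$ of the $\E_n(I)$ on one Hilbert space, compatible with inclusions.
Representations form a braided tensor category $\Rep(\E_n)$ \cite{GF}.

\begin{theorem}\label{ThmCFT}
$\E_n$ is a completely rational, diffeomorphism covariant conformal net of type $\mathrm{III}$ factors.
Every representation is a direct sum of irreducible ones, and the finite sums form a modular category.
Its simple objects, fusion rules and twists are those listed in Theorem~B for $\nu=n$.
\end{theorem}

This is well known.
The net $\E_1$ is the Virasoro net of central charge $\frac12$, which is completely rational with $\mu$-index $4$ \cite{KL}.
The inclusion $\E_1^{\otimes n}\subset\E_n$ has index $2^{n-1}$, so the same is true of $\E_n$ \cite{KLM,Longo}.
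Semisimplicity and modularity then follow from \cite{KLM}.
The sectors, of lowest weights $0$, $\frac12$ and $\frac n{16}$, and their fusion rules are found in \cite{MS,Bock}.
The twists are given by the spin and statistics theorem \cite{GL}.

We also need that representations can be specified on short intervals.
This is a version of \cite[Lemma~1.9]{BDH}.

\begin{lemma}\label{LemGluing}
A compatible family of normal representations $\rho_I$ of $\E_n(I)$, given for $|I|<\frac{4\pi}3$, extends uniquely to a representation of $\E_n$.
\end{lemma}

\begin{proof}
Given any interval $I$, choose an orientation preserving diffeomorphism $\varphi$ with $|\varphi(I)|<\frac\pi4$.
Write $\varphi=\varphi_m\cdots\varphi_1$, with $\varphi_s$ supported in an interval $J_s$ of length less than $\frac\pi4$ and implemented by a unitary $u_s\in\E_n(J_s)$.
With $u=u_m\cdots u_1$ and $w=\rho_{J_m}(u_m)\cdots\rho_{J_1}(u_1)$, define
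\[
\tilde\rho_I(x)=w^*\rho_{\varphi(I)}(uxu^*)\,w,\qquad x\in\E_n(I).
\]
Let $K\subset I$ be so short that $K$ and all $\varphi_s\cdots\varphi_1(K)$ have length less than $\frac\pi4$.
Any two intervals of such length lie in a common interval of length less than $\frac{4\pi}3$.
Induction on $s$ therefore gives $\tilde\rho_I=\rho_K$ on $\E_n(K)$.
These algebras generate $\E_n(I)$.
Hence $\tilde\rho_I$ is independent of all choices, and the $\tilde\rho_I$ form the unique extension.
\end{proof}

\section{The cone algebras of a vortex-free state}\label{SecCones}

In this section, we define the states $\omega_L$ and identify their cone algebras with algebras of the form $\RR_L(K)$.
The honeycomb lattice is drawn with edges of length one and with the origin at the center of a hexagon.
Its vertices are divided into even and odd ones.
Its edges are labeled $x,y,z$, each label occurring once at each vertex.
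We write $\A_\Lambda\subset\A$ for the $C^*$-algebra of the spins in $\Lambda\subset\V$.

\subsection{Vortex-free states}

Following \cite{Kitaev}, consider anticommuting self-adjoint unitaries $c_j,b_j^x,b_j^y,b_j^z$ for $j\in\V$.
For a vertex $j$, and for an edge $e$ with label $\alpha$ joining an even vertex $j$ to an odd vertex $k$, put
\[
D_j=b_j^xb_j^yb_j^zc_j,\qquad u_e=i\,b_j^\alpha b_k^\alpha .
\]
The $D_j$ are commuting self-adjoint unitaries, and so are the $u_e$.
We write $D_S$ and $u_\tau$ for their products over a finite set $S$ of vertices and a finite set $\tau$ of edges.
Then $D_S$ anticommutes with $u_e$ if exactly one end point of $e$ lies in $S$, and commutes with it otherwise.

A monomial in the generators is \emph{invariant} if it has an even number of factors at each vertex.
The span of the invariant monomials maps onto the algebra of local spin observables by the $*$-homomorphism $q$ with $q(i\,b_j^\alpha c_j)=\sigma_j^\alpha$.
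The kernel of $q$ is generated by the central elements $D_j-1$.
For a hexagon $p$, the \emph{plaquette operator} $W_p=q(u_{\partial p})$ is, up to sign, a product of six Pauli matrices.

\begin{definition}[Local Lagrangian]
A Lagrangian $L\subset\ell^2(\V)$ is \emph{local} if for every $m$ there is a constant $C_m$ with $|P_L(j,k)|\leq C_m(1+|j-k|)^{-m}$ for all $j,k\in\V$.
\end{definition}

Let $\tilde\omega$ be the Fock state of all the generators which restricts to the Fock state of $L$ on the $c_j$ and satisfies $\tilde\omega(u_e)=1$ for every edge.

\begin{definition}[Vortex-free state]
The \emph{vortex-free state} of a local Lagrangian $L$ is given on invariant monomials $a$ by
\begin{equation}\label{EqState}
\omega_L(q(a))=\sum_{S\subset\V\text{ finite}}\tilde\omega(aD_S).
\end{equation}
\end{definition}

This is the infinite volume form of Kitaev's projection onto $D_j=1$.
A term in \eqref{EqState} vanishes unless $aD_S$ commutes with all $u_e$.
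That happens for at most one $S$, since a finite set of vertices is determined by the edges leaving it.
The sum is unchanged if $a$ is replaced by $aD_j$, so $\omega_L$ is a well-defined linear functional.
It satisfies $\omega_L(W_p)=1$.
Positivity will follow from Prop.~\ref{PropFermionization}.

\begin{example}\label{ExKitaev}
Let $A$ be a bounded, invertible, real skew-symmetric matrix on $\V$ of finite range.
The positive spectral subspace $L$ of $iA$ is a local Lagrangian.
Choose paths $\gamma_{jk}=\gamma_{kj}$ of bounded length between the vertices with $A_{jk}\neq0$.
Then $\omega_L$ is the vortex-free state of the spin Hamiltonian
\begin{equation}\label{EqHamiltonian}
H_A=\frac i4\sum_{j,k}A_{jk}\,q(u_{\gamma_{jk}}c_jc_k).
\end{equation}
Kitaev's Hamiltonian, with two-spin couplings $J_x,J_y,J_z$ and the three-spin coupling $\kappa$ induced by a magnetic field, has this form.
In his phase $B$ with $\kappa\neq0$, for instance at $J_x=J_y=J_z\neq0$, the matrix $A$ is invertible with Chern number $\pm1$ \cite[\S6]{Kitaev}.
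Multiplying one momentum coordinate by an integer produces examples with any non-zero Chern number.
\end{example}

\subsection{Fermionization along a forest}

\begin{definition}[Cones and fans]
A \emph{cone} is a set of vertices that contains all vertices in the interior, and none outside the closure, of a planar sector with arbitrary apex and opening angle in $(0,2\pi)$.
A \emph{fan} is a partition $\V=\Lambda_1\sqcup\dots\sqcup\Lambda_N$, $N\geq2$, into cones with a common apex, numbered counterclockwise modulo $N$.
\end{definition}

In particular, a cone and its complement form a fan.

\begin{lemma}\label{LemForest}
For every fan, the lattice has a spanning forest $\T$ with components $\T_1,\dots,\T_N$, on vertex sets $V_1,\dots,V_N$, such that for each $i$:
\begin{enumerate}
\item[(i)] $V_i$ differs from $\Lambda_i$ by a finite set;
\item[(ii)] removing any edge $e$ from $\T_i$ leaves a finite component $S_e$;
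\item[(iii)] infinitely many edges of the lattice join $V_i$ to $V_{i+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
From any vertex, one of the three edges advances by at least $\frac12$ in a prescribed direction.
So each vertex of $\Lambda_i$ far from the apex is joined within $\Lambda_i$, by at most $20$ edges, to a vertex at distance at least $10$ from the boundary of the sector.
Two vertices of the latter kind outside a large disc about the apex are joined by a curve outside this disc that keeps the same distance from the boundary: use two circular arcs and the bisector.
The hexagons met by the curve contain a connecting lattice path.
Hence the graph induced on $\Lambda_i$ has exactly one infinite component, which contains all but finitely many of its vertices and has one end.

Attach the finitely many vertices outside these $N$ components, one at a time, to a neighboring component.
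This gives a partition into connected one-ended graphs with vertex sets $V_i$ satisfying (i).
By Halin's theorem \cite{Halin}, a connected, locally finite graph with one end has a spanning tree with one end, which gives (ii).
For (iii), cross the ray between $\Lambda_i$ and $\Lambda_{i+1}$ by short lattice paths arbitrarily far from the apex.
\end{proof}

Fix a fan and such a forest.
Discard the two $b$-generators of each edge of $\T$.
The remaining generators form an orthonormal basis of a ``real'' Hilbert space
\[
H_\T=H_1\oplus\dots\oplus H_N,
\]
where $H_i$ is spanned by those at the vertices of $V_i$.
On $\Cl(H_\T)$, the state $\tilde\omega$ is the Fock state of a Lagrangian $L_\T$.
It is the direct sum of $L$ and one line for each edge not in $\T$.
For consecutive indices $a,\dots,b$, we write $H_{[a,b]}=H_a\oplus\dots\oplus H_b$, and similarly $V_{[a,b]}$ and $\Lambda_{[a,b]}$ for unions.

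The following is a variant of the Jordan--Wigner solution of the model \cite{FZX}, with trees in place of chains.

\begin{proposition}\label{PropFermionization}
$\omega_L$ is a pure state.
Its GNS space can be identified with $\F^+_{L_\T}$ in such a way that $\RR(V_{[a,b]})=\RR_{L_\T}(H_{[a,b]})$ for all $a,b$.
\end{proposition}

\begin{proof}
Let $\mathcal B\subset\Cl(H_\T)$ be the tensor product of the commuting algebras $\Cl(H_i)^\ev$.
For a monomial $m\in\mathcal B$, let $\partial m$ be the set of vertices at which $m$ has an odd number of factors.
It meets each $V_i$ in an even number of points.
Hence there is a unique finite set $\tau(m)$ of edges of $\T$ whose boundary modulo $2$ is $\partial m$, and $\tau(m)$ is additive in $m$ modulo $2$.
The monomial $m\,u_{\tau(m)}$ is invariant, and the $u_e$ with $e\in\T$ commute with $\mathcal B$.
So
\[
\Phi(m)=q(m\,u_{\tau(m)})
\]
defines a $*$-homomorphism $\Phi\colon\mathcal B\to\A$.
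It is injective because $\mathcal B$ is simple.

We claim that $\Phi$ maps $\Cl(H_i)^\ev$ onto $\A_{V_i}$.
Let $a$ be an invariant monomial supported in $V_i$.
For $e\in\T_i$, the only edge of $\T$ leaving $S_e$ is $e$.
Multiplying $a$ by suitable $D_{S_e}$, which does not change $q(a)$, we can thus arrange that $a$ commutes with $u_e$ for all $e\in\T$.
Then $a$ contains both or neither of the $b$-generators of each such edge.
So $a$ is a multiple of $m\,u_\tau$, for a monomial $m\in\Cl(H_i)$ and a finite set $\tau$ of edges of $\T_i$.
Invariance says that $\tau$ has boundary $\partial m$.
Hence $m$ is even and $\tau=\tau(m)$, which proves the claim.

Now evaluate \eqref{EqState} at $a=m\,u_{\tau(m)}$, which commutes with $u_e$ for $e\in\T$.
A set $S$ contributes only if no edge of $\T$ leaves it.
As the components of $\T$ are infinite, this forces $S=\emptyset$.
Therefore $\omega_L(\Phi(m))=\tilde\omega(m)$.
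So $\omega_L$ is the vector state of $\Omega$ for the action of $\A\cong\mathcal B$ on $\F^+_{L_\T}$.

Let $e_1,e_2,\dots$ be distinct edges joining $V_i$ to $V_{i+1}$.
The $u_{e_r}$ fix $\Omega$ and eventually commute with any given monomial, so they converge strongly to $1$.
Since $u_{e_1}u_{e_r}$ is even in both $H_i$ and $H_{i+1}$, it follows that
$u_{e_1}\in\RR_{L_\T}(H_i)\vee\RR_{L_\T}(H_{i+1})$.
The algebra $\Cl(H_{[a,b]})^\ev$ is generated by the $\Cl(H_i)^\ev$ together with one such $u_e$ for each pair of neighbors.
Hence $\A_{V_{[a,b]}}$ generates $\RR_{L_\T}(H_{[a,b]})$.
Taking all indices and using Lemma~\ref{LemEvenDuality}, we see that $\A$ acts irreducibly.
\end{proof}

\subsection{Haag duality}

Let $\HH$ be the GNS space of $\omega_L$.
It remains to remove the finite difference between $V_i$ and $\Lambda_i$.

\begin{lemma}\label{LemInfinite}
If $\Lambda\subset\V$ contains infinitely many hexagons, then $\RR(\Lambda)$ is an infinite factor.
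\end{lemma}

\begin{proof}
The center of $\RR(\Lambda)$ commutes with $\A$, so it is trivial.
The $W_p$ fix the GNS vector, and thus converge strongly to $1$ as $p\to\infty$.
A normal tracial state would restrict to the unique trace of $\A_\Lambda$ and so vanish on all $W_p$ in $\Lambda$, which is impossible.
\end{proof}

\begin{proposition}\label{PropFan}
There is a unitary $\HH\to\F^+_{L_\T}$ that carries $\RR(\Lambda_{[a,b]})$ onto $\RR_{L_\T}(H_{[a,b]})$ for all $a,b$.
\end{proposition}

\begin{proof}
By Prop.~\ref{PropFermionization}, we need a unitary on $\HH$ that carries each $\RR(V_i)$ onto $\RR(\Lambda_i)$.
It suffices to move a single vertex $s$ from one part $V_i$ to another part $V_k$.
Write $\HH=\C^2\otimes\HH'$, where the first factor carries the spin at $s$.
By Lemma~\ref{LemInfinite}, there are isometries $v_1,v_2\in\RR(V_i\setminus\{s\})$ and $w_1,w_2\in\RR(V_k)$ with $\sum v_\alpha v_\alpha^*=\sum w_\alpha w_\alpha^*=1$.
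Define unitaries $Y_v,Y_w\colon\C^2\otimes\HH'\to\HH'$ by
\[
Y_v(\delta_\alpha\otimes\xi)=v_\alpha\xi,\qquad Y_w(\delta_\alpha\otimes\xi)=w_\alpha\xi .
\]
Then $Y_w^*Y_v$ carries $\RR(V_i)=M_2(\C)\otimes\RR(V_i\setminus\{s\})$ onto $\RR(V_i\setminus\{s\})$, and $\RR(V_k)$ onto $\RR(V_k\cup\{s\})$.
It commutes with the algebras of the other parts.
\end{proof}

Applying this to the fan $(\Lambda,\Lambda^c)$ and using Lemma~\ref{LemEvenDuality}, we obtain the first part of Theorem~A.

\begin{theorem}\label{ThmHaag}
For every local Lagrangian and every cone $\Lambda$, we have $\RR(\Lambda)'=\RR(\Lambda^c)$.
\end{theorem}

\section{The circle at infinity}

In this section, we construct the orthogonal transformation that takes the place of a frame, and use it to complete the proof of Theorem~A.

\subsection{The Chern number}

A \emph{Hilbert space over the circle} is a ``real'' Hilbert space with a ``real'' projection-valued measure $B\mapsto\chi_B$ on $S^1$.
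Bounded Borel functions on $S^1$ act on such a space.
One example is $H_0$.
Others are $\ell^2(\V)$ and $H_\T$, where a basis vector at the vertex $j$ is placed at the polar angle $t_j$ of $j$.
Let $\zeta(t)=e^{-it}$.

\begin{definition}[Tame Lagrangian]
An operator $X$ between Hilbert spaces over the circle is \emph{pseudolocal} if $\chi_{B}X\chi_{B'}\equiv0$ for all disjoint closed sets $B,B'\subset S^1$.
A Lagrangian $L$ is \emph{tame} if $P_L$ is pseudolocal and $\|[P_L,\zeta]\|_4<\infty$.
\end{definition}

For a tame Lagrangian with projection $P$, write $T_f=PfP$.
Since $T_{fg}-T_fT_g=Pf(1-P)gP$, H\"older's inequality gives
\begin{equation}\label{EqToeplitz}
\|T_{fg}-T_fT_g\|_2\leq\|[P,f]\|_4\,\|[P,g]\|_4 .
\end{equation}
In particular, $T_\zeta$ is unitary on $L$ up to Hilbert--Schmidt operators.
The \emph{Chern number} of $L$ is
\[
\nu(L)=-\ind\,(T_\zeta\colon L\to L).
\]

\begin{example}
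The Lagrangian $L_0$ is tame.
Off the diagonal, the kernel of $P_{L_0}$ is a constant multiple of $1/\sin\frac{t-t'}2$, and $[P_{L_0},\zeta]$ has rank $n$.
The operator $T_\zeta$ is the unilateral shift of multiplicity $n$, so $\nu(L_0)=n$.
\end{example}

\begin{lemma}\label{LemTame}
If $L$ is local, then $L$ and $L_\T$ are tame, and $\nu(L_\T)=\nu(L)$.
\end{lemma}

\begin{proof}
Both projections have rapidly decaying matrix entries.
If $t_j$ and $t_k$ range over disjoint closed sets, then $|j-k|\geq\delta(|j|+|k|)$ for some $\delta>0$.
This gives pseudolocality.
Next, $|\zeta(t_j)-\zeta(t_k)|\leq2|j-k|/|k|$.
By Schur's test, $[P,\zeta]$ is therefore the product of a bounded operator and the diagonal operator $|k|^{-1}$, whose entries are in $\ell^4$.
Finally, $T_\zeta$ is diagonal on the lines that make up $L_\T\ominus L$, so this summand has index zero.
\end{proof}

\begin{remark}
For a local Lagrangian, $\nu(L)$ is the usual real space Chern number \cite{ASS}, \cite[App.~C]{Kitaev}, up to a sign which depends on the convention for the orientation of the plane.
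Replacing $t_j$ by $-t_j$ replaces $T_\zeta$ by its adjoint, and thus changes the sign of $\nu$.
\end{remark}

\subsection{A frame at infinity}

\begin{theorem}\label{ThmFrame}
Let $L\subset H$ be a tame Lagrangian with $\nu(L)=n>0$.
Then there is a pseudolocal orthogonal transformation $U\colon H\to H_0$ with $UL=L_0$.
\end{theorem}

With compact operators in place of Hilbert--Schmidt operators, this would follow from the theorem of Brown, Douglas and Fillmore \cite{BDF}.
That version is too weak for (F1).
We use the following lemma instead, in which $\mathsf S$ is the unilateral shift of multiplicity one.

\begin{lemma}\label{LemAbsorb}
For any unitary $R$, the operator $\mathsf S\oplus R$ is unitarily equivalent to a Hilbert--Schmidt perturbation of $\mathsf S$.
\end{lemma}

\begin{proof}
Apply the Weyl--von Neumann theorem to a bounded logarithm of $R$.
It shows that $R\equiv R'$ for a diagonal unitary $R'$, whose eigenvalues we may take to be distinct.
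So $R'$ is multiplication by $z$ on $L^2(\mu)$, for an atomic probability measure $\mu$ on the unit circle.
Since $\mu$ is singular, Clark's theorem \cite{Clark} provides an inner function $\vartheta$ such that $R'$ is unitarily equivalent to a rank one perturbation of the compression of $\mathsf S$ to $H^2\ominus\vartheta H^2$.
Here $H^2$ is the Hardy space.
With respect to $H^2=\vartheta H^2\oplus(H^2\ominus\vartheta H^2)$, the shift is block diagonal up to rank one, and its first block is again a shift of multiplicity one.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{ThmFrame}]
Write $P,T_f$ for the operators belonging to $L$, and $P^0,T^0_f$ for those belonging to $L_0$.
By \eqref{EqToeplitz}, the operator $T_\zeta$ on $L$ differs from the partial isometry in its polar decomposition by a Hilbert--Schmidt operator.
As the index is $-n$, a further correction of finite rank gives an isometry with $n$-dimensional cokernel.
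By the Wold decomposition, this isometry is the direct sum of $n$ copies of $\mathsf S$ and a unitary.
Lemma~\ref{LemAbsorb} now yields a unitary $X\colon L\to L_0$ with
\[
XT_\zeta X^*\equiv T^0_\zeta .
\]
We extend $X$ by zero on $\bar L$.

We have $\|[P,\zeta^m]\|_4\leq m\|[P,\zeta]\|_4$ for $m\geq0$.
So \eqref{EqToeplitz} and a telescoping sum give $\|T_{\zeta^m}-T_\zeta^m\|_2=O(m^2)$.
Moreover, $\|XT_\zeta^mX^*-(T_\zeta^0)^m\|_2=O(m)$ and $(T^0_\zeta)^m=T^0_{\zeta^m}$.
Taking adjoints for negative $m$ and summing Fourier series, we obtain
\begin{equation}\label{EqSmooth}
XT_f\equiv T_f^0X\qquad\text{for all } f\in C^\infty(S^1).
\end{equation}

Let $B,B'$ be disjoint closed sets.
Choose smooth real functions $g$ and $f$ with disjoint supports, equal to $1$ near $B$ and near $B'$, respectively.
Pseudolocality of $P$ gives
\[
P\chi_{B'}-T_f\chi_{B'}=P(1-f)P\chi_{B'}\equiv0 .
\]
In the same way, $\chi_BP^0\equiv\chi_BT^0_g$.
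Since $X=P^0XP$, it follows from \eqref{EqSmooth} that
\[
\chi_BX\chi_{B'}\equiv\chi_BT^0_g\,X\,T_f\chi_{B'}\equiv\chi_BT^0_gT^0_f\,X\chi_{B'}\equiv0,
\]
where the last step uses $gP^0f\equiv0$.
Thus $X$ is pseudolocal.
So is its conjugate $\bar X$, which maps $\bar L$ unitarily onto $\bar L_0$.
We set $U=X+\bar X$.
\end{proof}

\subsection{Comparison of the two nets}

Let $L$ be a local Lagrangian with $\nu(L)=n>0$.
Take a fan with apex at the origin and $N\geq3$ equal opening angles, together with a forest as in Lemma~\ref{LemForest}.
Let $I_i\subset S^1$ be the closed arc of directions of $\Lambda_i$, and let $J_i$ be the closed arc from the midpoint of $I_i$ to the midpoint of $I_{i+1}$.
Lemma~\ref{LemTame} and Thm.~\ref{ThmFrame} give a pseudolocal orthogonal transformation $U\colon H_\T\to H_0$ with $UL_\T=L_0$.

We now correct $U$ so that it becomes strictly local at the scale of the fan.
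The index count in the proof is modeled on the flow of a unitary, see \cite[App.~C]{Kitaev} and \cite{GNVW}.

\begin{proposition}\label{PropStraighten}
There is an orthogonal transformation $U'\equiv U$ such that for all $i$,
\[
U'H_i\subset H_0(J_{i-1}\cup J_i)\qquad\text{and}\qquad H_0(J_i)\subset U'(H_i\oplus H_{i+1}).
\]
\end{proposition}

\begin{proof}
Let $p_i$ be the projection onto $H_i$.
It commutes with all $\chi_B$, and $p_i\equiv\chi_{I_i}p_i$.
Put $q_i=Up_iU^*$.
For a closed set $B$, pseudolocality of $U$ and the relation $\sum q_i=1$ give
\begin{equation}\label{EqQ}
\chi_Bq_i\equiv0\quad\text{if }B\cap I_i=\emptyset,
\qquad\quad
\chi_Bq_i\equiv\chi_B\quad\text{if }B\subset\operatorname{int}I_i .
\end{equation}
Also, $q_i$ is pseudolocal, since products of pseudolocal operators are pseudolocal.
(Between two factors, insert $\chi_C+\chi_{S^1\setminus C}$ for a small neighborhood $C$ of one of the two closed sets.)

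Let $e_k=\chi_{J_k}$ on $H_0$.
We claim that $e_k$ commutes with $q_i$ up to Hilbert--Schmidt operators.
Let $B$ be the union of two small closed arcs around the end points of $J_k$.
By \eqref{EqQ} and its adjoint, both $\chi_Bq_i$ and $q_i\chi_B$ agree with $\chi_{B\cap I_i}$ up to such operators.
Hence
\[
e_kq_i(1-e_k)\equiv\chi_{J_k\setminus B}\;q_i\;\chi_{S^1\setminus(J_k\cup B)}\equiv0,
\]
because the last two sets have disjoint closures.
This proves the claim.

It follows that the positive contraction $e_kq_ke_k$ is idempotent up to Hilbert--Schmidt operators.
Let $e_k^-$ be its spectral projection for $[\frac12,1]$, and let $e_k^+=e_k-e_k^-$.
By \eqref{EqQ}, we have $e_kq_i\equiv0$ unless $i\in\{k,k+1\}$.
Thus
\[
e_k^-\equiv e_kq_k,\qquad e_k^+\equiv e_kq_{k+1},\qquad q_i':=e_{i-1}^++e_i^-\equiv q_i .
\]
The $q_i'$ are mutually orthogonal ``real'' projections with sum $1$.
Applying \eqref{EqQ} to small arcs in either half of $J_k$ shows that $e_k^-$ and $e_k^+$ have infinite rank.

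The operators $q_i'U\colon H_i\to\ran q_i'$ are ``real'', and they are unitary up to Hilbert--Schmidt operators.
Their direct sum is a Hilbert--Schmidt perturbation of $U$, so their indices add up to zero.
Moving a ``real'' line from $\ran e_k^-$ to $\ran e_k^+$ raises the $k$-th index by one and lowers the $(k+1)$-st by one.
After finitely many such moves and their inverses, all indices vanish.
By polar decomposition and a correction of finite rank, we find orthogonal transformations $U_i\colon H_i\to\ran q_i'$ with $U_i\equiv q_i'U|_{H_i}$.
Let $U'=\bigoplus U_i$.
The two inclusions hold because $q_i'\leq e_{i-1}+e_i$ and $e_i\leq q_i'+q_{i+1}'$.
\end{proof}

The next theorem completes Theorem~A.
For negative Chern number, apply it with $-t_j$ in place of $t_j$.

\begin{theorem}\label{ThmNets}
For every $\eps>0$, there is a unitary $\Theta\colon\HH\to\F^+_{L_0}$ such that
\begin{equation}\label{EqInterlace}
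\Theta\,\RR(\Lambda_I)\,\Theta^*\subset\E_n(I^\eps),
\qquad
\E_n(I)\subset\Theta\,\RR(\Lambda_{I^\eps})\,\Theta^*
\end{equation}
for all intervals $I$ with $|I|<2\pi-2\eps$.
\end{theorem}

\begin{proof}
Choose $N\geq3$ with $4\pi/N\leq\eps$.
Since $U'P_{L_\T}U'^*\equiv P_{L_0}$, (F1) gives a unitary $\Theta_1\colon\F_{L_\T}\to\F_{L_0}$ that implements $U'$.
If it is odd, replace it by $\Theta_1c(v)$ for a unit vector $v=\bar v\in H_1$.
This is harmless, as conjugation by $c(v)$ preserves each $\Cl(H_{[a,b]})^\ev$.
Then $\Theta_1$ maps $\F^+_{L_\T}$ onto $\F^+_{L_0}$, and it carries $\RR_{L_\T}(H_{[a,b]})$ onto $\RR_{L_0}(U'H_{[a,b]})$.
Let $\Theta$ be its composition with the unitary of Prop.~\ref{PropFan}.

The cone $\Lambda_I$ lies in the union of those $\Lambda_i$ for which $I_i$ meets $I$.
For these $i$, we have $J_{i-1}\cup J_i\subset I^\eps$.
Likewise, $I$ is covered by the $J_i$ that meet it, and for these $i$, we have $\Lambda_i\cup\Lambda_{i+1}\subset\Lambda_{I^\eps}$.
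So \eqref{EqInterlace} follows from Prop.~\ref{PropStraighten}.
\end{proof}

\section{The sixteenfold way}

We now use Thm.~\ref{ThmNets} to carry sectors, with their fusion and braiding, between the plane and the circle.
The argument follows the pattern of \cite[Thm.~C]{Posets}, which treats nets interlaced up to a bounded distance.
Our nets are interlaced only up to an angle, and by a unitary that depends on the angle, so an extra step is needed to reach all cones.

\subsection{Superselection sectors}\label{SecSectors}

We view $\A$ as acting on $\HH$.
A representation $\pi$ of $\A$ is \emph{normal on} $\Lambda\subset\V$ if its restriction to $\A_\Lambda$ extends to a normal representation $\pi_\Lambda$ of $\RR(\Lambda)$.

\begin{lemma}\label{LemNormal}
A non-zero representation $\pi$ of $\A$ is a superselection sector if and only if it is normal on $\Lambda_I$ for every interval $I$.
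\end{lemma}

\begin{proof}
The condition is necessary, because $\Lambda_I$ is the complement of a cone.
Conversely, every cone lies in the union of some $\Lambda_I$ and a finite set, and adding a finite set only tensors $\RR(\Lambda_I)$ with a matrix algebra.
So $\pi$ is normal on every cone $\Lambda$.
By Lemma~\ref{LemInfinite}, the representation $\pi_{\Lambda^c}$ is faithful.
Its commutant contains $\pi_\Lambda(\RR(\Lambda))$ and is therefore properly infinite.
The same holds for the GNS representation.
Two faithful normal representations on separable Hilbert spaces with properly infinite commutants are unitarily equivalent.
\end{proof}

By Thm.~\ref{ThmHaag} and Lemma~\ref{LemInfinite}, the sectors form a braided $W^*$-tensor category \cite{Naaijkens,Ogata,Posets}.
Its tensor product is Connes fusion, which by \cite[Thm.~A]{FLPS} can be computed by composing endomorphisms.
We recall the formulas.

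A sector is \emph{localized} in a cone $\Lambda$ if it acts on $\HH$ and is the identity on $\A_{\Lambda^c}$.
Every sector is equivalent to one of this kind.
By Haag duality, $\pi_\Delta$ is then an endomorphism of $\RR(\Delta)$ for each cone $\Delta\supset\Lambda$, and intertwiners between such sectors lie in $\RR(\Lambda)$.
The tensor product is the sector localized in $\Lambda$ given by
\begin{equation}\label{EqTensor}
(\pi\otimes\pi')_\Lambda=\pi_\Lambda\circ\pi'_\Lambda,
\qquad
x\otimes y=x\,\pi_\Lambda(y),
\end{equation}
where $x$ and $y$ are intertwiners with sources $\pi$ and $\pi'$.
For the braiding, choose a cone $\Delta$ containing $\Lambda$ and a second, disjoint cone $\hat\Lambda$ on a prescribed side of $\Lambda$.
Let $u\in\RR(\Delta)$ be a unitary intertwiner from $\pi$ to a sector localized in $\hat\Lambda$.
Then
\begin{equation}\label{EqBraiding}
\beta(\pi,\pi')=\pi'_\Delta(u^*)\,u .
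\end{equation}
The resulting braided category is independent of the choices, up to equivalence.

The same formulas, with intervals in place of cones, define the structure of $\Rep(\E_n)$ \cite{GF}.
We prescribe the same side in both settings, namely the one for which a representation of lowest weight $h$ has twist $e^{2\pi ih}$.
The other side gives the reversed braiding.

\subsection{Comparison of representations}

Let $\nu(L)=n>0$ and $0<\eps<\frac1{100}$.
We identify $\HH$ with $\F^+_{L_0}$ by the unitary of Thm.~\ref{ThmNets}, and we discard zero representations on both sides.

Let $\rho$ be a representation of $\E_n$.
If $j\in\Lambda_I$ and $|I|<2\pi-2\eps$, then $\A_{\{j\}}\subset\E_n(I^\eps)$ by \eqref{EqInterlace}.
The restriction of $\rho_{I^\eps}$ to $\A_{\{j\}}$ does not depend on $I$, as one sees by passing to a smaller interval around $t_j$.
Any two vertices lie in a common such $\Lambda_I$, so these restrictions commute.
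They therefore define a representation $F(\rho)$ of $\A$.
By construction, it is normal on $\Lambda_I$ for $|I|<2\pi-2\eps$, with
\begin{equation}\label{EqF}
F(\rho)_{\Lambda_I}=\rho_{I^\eps}|_{\RR(\Lambda_I)} .
\end{equation}

\begin{proposition}\label{PropReps}
The representations $F(\rho)$ are precisely the superselection sectors of $\omega_L$.
An operator intertwines $\rho$ and $\rho'$ if and only if it intertwines $F(\rho)$ and $F(\rho')$.
\end{proposition}

\begin{proof}
Call a representation $\pi$ of $\A$ \emph{admissible} if it is normal on $\Lambda_I$ whenever $|I|\leq\frac{3\pi}2$.
Every sector is admissible, and so is every $F(\rho)$.

Let $\pi$ be admissible.
For $|I|<\frac{4\pi}3$, let $\rho_I$ be the restriction of $\pi_{\Lambda_{I^\eps}}$ to $\E_n(I)$, which makes sense by \eqref{EqInterlace}.
This family is compatible, so by Lemma~\ref{LemGluing} it extends to a representation $\rho$.
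For $a\in\A_{\{j\}}$ and a short interval $I$ around $t_j$, we have
\[
F(\rho)(a)=\rho_{I^\eps}(a)=\pi_{\Lambda_{I^{2\eps}}}(a)=\pi(a).
\]
Thus $\pi=F(\rho)$, and so $\pi$ is normal on $\Lambda_I$ for $|I|<2\pi-2\eps$.
Admissibility does not involve $\eps$, so this conclusion holds for every small $\eps$.
By Lemma~\ref{LemNormal}, $\pi$ is a sector.
Hence sectors, admissible representations and representations of the form $F(\rho)$ are all the same.

An intertwiner from $\rho$ to $\rho'$ clearly intertwines $F(\rho)$ and $F(\rho')$.
Conversely, let $x$ intertwine the latter, and let $I$ be a short interval.
By \eqref{EqF}, $x$ intertwines $\rho_{I^{2\eps}}$ and $\rho'_{I^{2\eps}}$ on $\RR(\Lambda_{I^\eps})$, which contains $\E_n(I)$.
Each local algebra of $\E_n$ is generated by those of short intervals, so $x$ intertwines $\rho$ and $\rho'$.
\end{proof}

\subsection{Comparison of fusion and braiding}

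The following theorem contains Theorem~B.

\begin{theorem}\label{ThmMain}
Let $L$ be a local Lagrangian with $\nu=\nu(L)\neq0$.
The category of superselection sectors of $\omega_L$ is equivalent, as a braided $W^*$-tensor category, to $\Rep(\E_{|\nu|})$ if $\nu>0$, and to $\Rep(\E_{|\nu|})$ with the reversed braiding if $\nu<0$.
Its simple objects, fusion rules and twists are those listed in Theorem~B.
\end{theorem}

\begin{proof}
Suppose first that $\nu=n>0$.
Fix an interval $J$ of length $\frac1{10}$, and put $\Lambda=\Lambda_{J^{2\eps}}$.
Let $\rho$ be localized in $J$.
If $j\notin\Lambda$, then $t_j$ has a neighborhood $I$ such that $I^\eps$ is disjoint from $J$.
By \eqref{EqF}, $F(\rho)$ is the identity on $\A_{\{j\}}$.
So $F(\rho)$ is localized in $\Lambda$.
Every representation of $\E_n$ is equivalent to one localized in $J$.
By Prop.~\ref{PropReps}, $F$ is therefore an equivalence from representations localized in $J$ to sectors localized in $\Lambda$, and it is the identity on intertwiners.

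Let $\rho'$ also be localized in $J$.
By \eqref{EqF}, the endomorphisms $F(\rho)_\Lambda$ and $F(\rho')_\Lambda$ are the restrictions of $\rho_{J^{3\eps}}$ and $\rho'_{J^{3\eps}}$ to $\RR(\Lambda)$.
Consequently,
\[
F(\rho\otimes\rho')_\Lambda
=\rho_{J^{3\eps}}\circ\rho'_{J^{3\eps}}\big|_{\RR(\Lambda)}
=F(\rho)_\Lambda\circ F(\rho')_\Lambda .
\]
A sector localized in $\Lambda$ is determined by this endomorphism, so $F(\rho\otimes\rho')=F(\rho)\otimes F(\rho')$.
An intertwiner $y$ lies in $\E_n(J)\subset\RR(\Lambda)$ and satisfies $F(\rho)_\Lambda(y)=\rho_J(y)$.
In view of \eqref{EqTensor}, $F$ is a strict tensor functor.

Let $\hat J$ be the interval $J$ rotated by one radian to the prescribed side, and let $K\supset J\cup\hat J$ be an interval of length $2$.
Choose a unitary intertwiner $u\in\E_n(K)$ from $\rho$ to a representation $\hat\rho$ localized in $\hat J$.
Then $u$ also intertwines $F(\rho)$ and $F(\hat\rho)$.
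The latter is localized in $\hat\Lambda=\Lambda_{\hat J^{2\eps}}$, which is disjoint from $\Lambda$ and lies on the prescribed side of it within $\Delta=\Lambda_{K^{2\eps}}$.
So \eqref{EqBraiding} and \eqref{EqF} give
\[
\beta\bigl(F(\rho),F(\rho')\bigr)=F(\rho')_\Delta(u^*)\,u=\rho'_K(u^*)\,u=\beta(\rho,\rho').
\]
Thus $F$ is braided.

If $\nu<0$, we run the same argument with $-t_j$ in place of $t_j$.
This changes the sign of the Chern number and exchanges the two sides in \eqref{EqBraiding}, so it gives the reversed braiding.
The list of sectors follows from Thm.~\ref{ThmCFT}, since reversing the braiding conjugates the twists.
\end{proof}

The categories in Thm.~\ref{ThmMain} are the sixteen minimal modular extensions of the category of super vector spaces, and these are distinguished by the twist $e^{2\pi i\nu/16}$; see \cite{Kitaev,Sixteen}.
We obtain the sixteenfold way in its usual form.

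\begin{corollary}
Two vortex-free states with non-zero Chern numbers have equivalent braided categories of sectors if and only if their Chern numbers agree modulo $16$.
\end{corollary}

Together with Example~\ref{ExKitaev}, the theorem also settles the case of the original model.

\begin{corollary}
The vortex-free state of Kitaev's honeycomb model in phase $B$ with $\kappa\neq0$ has exactly three irreducible superselection sectors $1,\psi,\sigma$.
They obey the Ising fusion rules, and $\sigma$ has dimension $\sqrt2$ and twist $e^{\pm i\pi/8}$.
\end{corollary}

\appendix
\section{A gapped Hamiltonian}\label{AppGap}

This appendix is not used in the proofs above.
It records an elementary estimate which shows that the states of Example~\ref{ExKitaev} are gapped ground states of finite range interactions.
Let $A$ and $L$ be as there, put $h=iA$, and let $g>0$ be a lower bound for $|h|$.

\begin{proposition}
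If $\lambda$ is sufficiently large, then the derivation $\delta$ given by the commutator with $H_A+\lambda\sum_p(1-W_p)$ satisfies
\[
\omega_L(a^*\delta(a))\geq g\,\bigl(\omega_L(a^*a)-|\omega_L(a)|^2\bigr)
\]
for all local observables $a$.
\end{proposition}

\begin{proof}
Use the representation on $\F^+_{L_\T}$ from Prop.~\ref{PropFermionization}.
In it, the terms of \eqref{EqHamiltonian} and the $W_p$ act by the same formulas as before, with $u_e$ replaced by $1$ for $e\in\T$.
The space $\F_{L_\T}$ is a direct sum of copies of $\F_L$, labeled by the finite set $s$ of edges outside $\T$ on which $u_e=-1$.
Let $n(s)$ be the number of \emph{vortices}, that is, of hexagons containing an odd number of edges of $s$.
If $n(s)=0$, then $s$ is the set of edges leaving a finite set of vertices.
As $s$ avoids $\T$, this forces $s=\emptyset$.

Let $h^s_{jk}=(-1)^{|s\cap\gamma_{jk}|}h_{jk}$.
Computing commutators with monomials shows that $\delta(a)\Omega=Ha\Omega$, where $H$ acts on the summand $s$ by
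\[
H^s=d\Gamma(h|_L)+\frac14\sum_{j,k}(h^s-h)_{jk}\,c_jc_k+2\lambda\,n(s).
\]
Here $d\Gamma$ denotes second quantization.
The operator $H^\emptyset$ annihilates $\Omega$ and is at least $g$ on its orthogonal complement.
It remains to show that $H^s\geq g$ for $s\neq\emptyset$.

Choose a smooth even function $f$ with $f(x)\geq|x|$ for all $x$ and with equality for $|x|\geq g$.
Put $G(x)=\frac12(x+f(x))\geq0$.
For a unit vector $\xi\in\F_L$ with boundedly many particles, define a positive operator $C$ by $\langle v,Cv\rangle=\frac12\|c(v)^*\xi\|^2$.
Then $\tr(C^{1/2}G(h)C^{1/2})$ is the expectation of $d\Gamma(h|_L)$ in $\xi$.
For a trace class operator $X$, the number $\tr(CX)$ is the expectation of $\frac12\sum X_{jk}c_jc_k$.
Since $h^s-h$ has finite rank, $f(h^s)-f(h)$ is of trace class, and it is a symmetric matrix because $f$ is even.
The inequality $\tr(C^{1/2}G(h^s)C^{1/2})\geq0$ therefore reads
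\[
\langle\xi,H^s\xi\rangle\geq2\lambda\,n(s)-\tfrac14\tr\bigl(f(h^s)-f(h)\bigr).
\]

Let $r$ be the distance from a vertex $j$ to the nearest vortex.
On a disc about $j$ of radius $r-O(1)$, the matrices $h^s$ and $h$ are conjugate by a diagonal matrix of signs.
So their powers have the same entry at $(j,j)$, up to an exponent proportional to $r$.
Approximating $f$ by polynomials gives $|f(h^s)_{jj}-f(h)_{jj}|\leq C_1(1+r)^{-3}$, with $C_1$ independent of $s$ and $j$.
Summing over $j$ bounds the trace by $C_2\,n(s)$.
Hence $H^s\geq g$ for $s\neq\emptyset$ as soon as $2\lambda\geq g+\frac14C_2$.
\end{proof}

\end{document}
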